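\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Sh}{\operatorname{Sh}}

\begin{document}

\title[Kazhdan projections from fixed points]{Kazhdan projections from fixed points, and the non-openness of strong property (T)}
\author{Claude}
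\date{Autonomous unpublished manuscript}

\begin{abstract}
De la Salle characterized Kazhdan projections by the existence of one measure which halves the displacement of every vector. We show that, for classes of Banach space representations stable under subrepresentations, ultraproducts and $\ell_p$-sums, such a measure exists as soon as each affine action has almost fixed points. In particular Lafforgue's strong property (T) is a fixed point property. We then decide whether de la Salle's openness theorems extend to strong property (T) itself. They do not: we construct a continuous family of graphical small cancellation groups and determine exactly which of them have strong property (T). It follows that strong property (T) is not open, and not even $F_{\sigma\delta}$, in the space of marked groups, and that it is not implied by the fixed point property for uniformly bounded representations. We also obtain acylindrically hyperbolic groups with strong Banach property (T), which disproves a conjecture stated by Lajoinie-Dodel.
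\end{abstract}
\maketitle

\section{Introduction}

Consider a group $G$ generated by a finite symmetric set $S$, and write $\ell$ for the word length. For an affine action $\sigma$ of $G$ on a Banach space $E$, put $\delta_S^\sigma(x)=\max_{s\in S}\|\sigma(s)x-x\|$. Suppose that a finitely supported complex measure $m$ of mass $1$ satisfies
\begin{equation}\label{eq:halving}
\delta_S^\sigma(\sigma(m)x)\leq \tfrac12\,\delta_S^\sigma(x)\quad\text{for all }x\in E.
\end{equation}
The distance from $x$ to $\sigma(m)x$ is at most a constant times $\delta_S^\sigma(x)$, so the points $\sigma(m)^nx$ converge geometrically to a fixed point. When $\sigma$ is linear, the limit defines a projection onto the invariant vectors.

The main theorem of de la Salle's paper \cite{dlS} is a converse. Let $\cF$ be a class of representations with $\sup_{\pi\in\cF}\max_{s\in S}\|\pi(s)\|<\infty$, and let $\cC_\cF(G)$ be the completion of $\C[G]$ for the seminorm $\sup_{\pi\in\cF}\|\pi(\cdot)\|$. A \emph{Kazhdan projection} is a limit in $\cC_\cF(G)$ of measures of mass $1$ which acts in each $\pi\in\cF$ as a projection onto the invariant vectors. By \cite[Theorem 1.2]{dlS}, it exists if and only if a single $m$ satisfies \eqref{eq:halving} for all $\pi\in\cF$. As \eqref{eq:halving} involves finitely many group elements, the existence of a Kazhdan projection \emph{together with} the vanishing of $H^1$ survives perturbations of the representations and of the group \cite[Theorems 1.3 and 5.12]{dlS}.

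Our first result removes the uniformity from this criterion.

\begin{defn}
A class of representations is \emph{saturated} if it is stable under isometric equivalence, subrepresentations, ultraproducts, and finite $\ell_p$-sums for some $1\leq p<\infty$. Saturated classes of Banach spaces are defined in the same way, and are required to contain a nonzero space.
\end{defn}

\begin{thm}\label{thm:pointwise}
For a saturated class $\cF$, the following are equivalent.
\begin{enumerate}
\item $\cC_\cF(G)$ has a Kazhdan projection and $H^1(G;\pi)=0$ for all $\pi\in\cF$.
\item There is a compactly supported measure $m$ of mass $1$ such that \eqref{eq:halving} holds for every affine action with linear part in $\cF$.
\item $\inf_x\delta_S^\sigma(x)=0$ for every affine action $\sigma$ with linear part in $\cF$.
\end{enumerate}
\end{thm}

We prove this for compactly generated locally compact groups. For saturated classes, the Kazhdan projection in the hypotheses of the openness theorems is therefore automatic. Without stability under sums it is not (Remark \ref{rem:sums}).

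For a class $\cE$ of Banach spaces, let $\cF(\cE,s\ell+C)$ be the class of representations on spaces in $\cE$ with $\|\pi(g)\|\leq e^{s\ell(g)+C}$. Following Lafforgue \cite{Laf08,Laf09}, $G$ has \emph{strong property (T) with respect to $\cE$} if
\begin{equation}\label{eq:strongT}
\exists s>0,\ \forall C>0,\quad \cC_{\cF(\cE,s\ell+C)}(G)\text{ has a Kazhdan projection.}
\end{equation}
It has \emph{strong Banach property (T)} if this holds for every class of nontrivial type. Theorem \ref{thm:pointwise} gives a Delorme--Guichardet theorem (Corollary \ref{cor:DG}): for saturated $\cE$, \eqref{eq:strongT} is equivalent to the fixed point property for affine actions of small exponential growth.

The applications in \cite{dlS} fall short of strong property (T) by one exchange of quantifiers, in two places which are both pointed out there. First, recall that $G$ has $(\overline{\mathrm F}_\cE)$ if every affine action on a space in $\cE$ with uniformly bounded linear part has a fixed point. For suitable $\cE$ this gives \eqref{eq:strongT}, but with $s$ depending on $C$ \cite[Corollary 5.8]{dlS}. Second, a group with strong property (T) has finitely presented covers with Kazhdan projections, but the cover depends on $C$ \cite[Corollary 5.15]{dlS}. One would like to remove the dependence on $C$. Our second result shows that this is impossible in both cases.

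\begin{thm}\label{thm:family}
There is a continuous map $\bL=(L_i)_{i\geq1}\mapsto G_\bL$, from the space of sequences of positive integers to the space of marked groups on two generators, with the following properties. Each $G_\bL$ is torsion-free, acylindrically hyperbolic, and a direct limit of hyperbolic groups. Moreover:
\begin{enumerate}
\item $G_\bL$ has $(\overline{\mathrm F}_\cE)$ for every class $\cE$ of nontrivial type.
\item If $\liminf L_i<\infty$, then $G_\bL$ has strong Banach property (T).
\item If $L_i\to\infty$, then $G_\bL$ has an affine action without fixed point on a Hilbert space, whose linear part satisfies $\|\pi(g)\|\leq e^{o(\ell(g))}$. In particular it does not have strong property (T) with respect to Hilbert spaces.
\end{enumerate}
\end{thm}

Here are the consequences. In this list $\cE$ is any saturated class of nontrivial type, for example the Hilbert spaces. For the other saturated classes, only finite groups have $(\overline{\mathrm F}_\cE)$ or strong property (T); see \S\ref{sub:type}.
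\begin{itemize}
\item (Corollary \ref{cor:notopen}) Strong property (T) with respect to $\cE$ is not open in the space of marked groups. Some group with this property is not a quotient of any finitely presented group with this property.
\item (Corollary \ref{cor:notopen}) Property $(\overline{\mathrm F}_\cE)$ does not imply strong property (T) with respect to $\cE$.
\item (Corollary \ref{cor:borel}) The marked groups with strong property (T) with respect to $\cE$ form a $G_{\delta\sigma}$ set which is not $F_{\sigma\delta}$. So the form ``$\exists s\,\forall C$, an open condition holds'' given by the local characterization is optimal.
\item (Corollary \ref{cor:embedding}) A group with strong Banach property (T) can act non-elementarily on a hyperbolic space, contrary to \cite[Conjecture 1.2]{Laj}. Every countable group embeds in a $2$-generated group with strong Banach property (T).
\end{itemize}
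The groups $G_\bL$ are infinitely presented. We do not know whether $(\overline{\mathrm F}_\cE)$ implies strong property (T) for finitely presented groups, and our results do not decide Shalom's conjecture on uniformly Lipschitz actions of hyperbolic groups.

\subsection*{Comparison with previous work}
For isometric representations on superreflexive spaces, the passage from fixed points to Kazhdan projections is \cite[Proposition 3.6]{dlS}, which relies on Dru\c{t}u--Nowak \cite{DN}. Theorem \ref{thm:pointwise} needs neither isometries nor reflexivity. Its proof adds a minimax argument to the ultraproducts of \cite{dlS}. For unitary representations, condition (3) goes back to Shalom \cite{Sha}.

To our knowledge, the earlier noncompact examples of strong property (T) all derive from higher rank algebraic groups and their lattices \cite{Laf08,Laf09,Liao,dLdlS15,dlS19,Yao} or from $\widetilde A_2$-buildings \cite{LdlSW}. Strong property (T) fails for infinite hyperbolic groups \cite{Laf08} and for relatively hyperbolic groups \cite{Laj}. The use of graphical relators to force fixed point properties is due to Gromov \cite{Gro}; see \cite{NS} for isometric actions on Banach spaces and \cite{Nay} for non-isometric actions on Hilbert spaces. The closest result to Theorem \ref{thm:family} (1) is an acylindrically hyperbolic group with $(\overline{\mathrm F}_\cE)$ for uniformly curved spaces, which Dru\c{t}u and Mackay \cite{DM} deduce from \cite{MO,dLdlS21}. Our relators encode a Fourier matrix, and the way in which type enters is borrowed from \cite{Laf09}.

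The Hilbert space in Theorem \ref{thm:family} (3) is modelled on Lafforgue's construction for hyperbolic groups \cite[Th\'eor\`eme 1.4]{Laf08}. The new difficulty is to treat infinitely many scales at once. To do so we perturb closest point projections until coarse equalities become exact, an idea taken from \cite{BBFS}.

\section{Preliminaries}

\subsection{Representations and affine actions}\label{sub:rep}
In this subsection and in Section \ref{sec:pointwise}, $G$ is a separable locally compact group with a compact symmetric generating set $S\ni1$, and $C_c(G)$ replaces $\C[G]$. Banach spaces are complex and actions are strongly continuous. For every class $\cF$ that we consider, $\sup_{\pi\in\cF}\|\pi(g)\|$ is bounded on compact sets. Hence for each compact $Q\subset G$ there is $C_Q$ such that
\begin{equation}\label{eq:CQ}
\|\sigma(g)x-x\|\leq C_Q\,\delta_S^\sigma(x)\qquad(g\in Q)
\end{equation}
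for all affine actions with linear part in $\cF$. The ultraproduct of representations $(\pi_i,E_i)$ acts on the closed span of the vectors $(\pi_i(f)x_i)_\cU$ with $f\in C_c(G)$; see \cite[\S4.3]{dlS}. We use two results of that paper.

\begin{thm}[{\cite[Theorem 3.9]{dlS}}]\label{thm:dlS}
$\cC_\cF(G)$ has a Kazhdan projection if and only if some compactly supported measure $m$ of mass $1$ satisfies \eqref{eq:halving} for all representations in $\cF$. For such an $m$, an affine action with linear part in $\cF$ has a fixed point if and only if it satisfies \eqref{eq:halving}.
\end{thm}

\begin{prop}[{\cite[Proposition 4.12]{dlS}}]\label{prop:ultra}
Let $\sigma_i$ be affine actions with linear parts $\pi_i\in\cF$, whose cocycles $g\mapsto\sigma_i(g)0$ are pointwise bounded and equicontinuous at $1$. For any ultrafilter $\cU$, the formula $\sigma(g)(x_i)_\cU=(\sigma_i(g)x_i)_\cU$ defines a continuous affine action whose linear part is the ultraproduct of the $\pi_i$, and $\delta_S^\sigma((x_i)_\cU)=\lim_\cU\delta_S^{\sigma_i}(x_i)$.
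\end{prop}

\subsection{Type}\label{sub:type}
A class $\cE$ has \emph{nontrivial type} if there are $p\in(1,2]$ and $T$ such that $\E\|\sum\varepsilon_lx_l\|^p\leq T^p\sum\|x_l\|^p$ for all finite families $(x_l)$ in spaces of $\cE$, where the $\varepsilon_l$ are independent uniform signs. A saturated class contains all Hilbert spaces, by Dvoretzky's theorem. If it does not have nontrivial type, it contains $\ell_1$ \cite{Pis}. Every infinite finitely generated group acts isometrically without fixed point on $\{v\in\ell_1(G):\sum v=1\}$, so nontrivial type is the optimal range in Theorem \ref{thm:family}.

The next lemma is a weak form of Bourgain's Hausdorff--Young inequality \cite{Bou}. Finite sets carry the uniform probability measure.

\begin{lem}\label{lem:walsh}
If $\cE$ has nontrivial type, there is $\theta>0$ such that for all $n$, all $E\in\cE$ and all $f\colon\F_2^n\to E$,
\[\E_u\big\|\E_j(-1)^{u\cdot j}f(j)\big\|\leq2e^{-\theta n}\max_j\|f(j)\|.\]
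\end{lem}
\begin{proof}
Let $W_nf(u)=\E_j(-1)^{u\cdot j}f(j)$, and let $w_n\leq1$ be the norm of $W_n$ on $L_p(\F_2^n;E)$. If $(e_l)$ is the standard basis, then
\[W_nf(u)=\E_j(-1)^{u\cdot j}\,\frac1n\sum_{l=1}^n(-1)^{u_l}f(j+e_l).\]
So $w_n\leq Tn^{1/p-1}$, which is at most $\frac12$ for some $n=n_0$. By Fubini's theorem $w_{n+n'}\leq w_nw_{n'}$. Take $\theta=(\log2)/n_0$.
\end{proof}

\subsection{Graphical small cancellation}\label{sub:sc}
A \emph{labelled graph} is an oriented graph with edges labelled by $a$ or $b$, in which no two edges with the same label have the same origin or the same end. A path reads a word in $a^{\pm1},b^{\pm1}$, and it is \emph{reduced} if it does not backtrack. We write $|\Theta|$ for the number of vertices of a graph, and $|\gamma|$ for the length of a path.

\begin{defn}\label{defn:admissible}
A sequence $(\Theta_i,\rho_i)_{i\geq1}$ of finite connected labelled graphs and integers $\rho_i\geq2^i$ is \emph{admissible} if, for every $i$,
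\begin{itemize}
\item $\Theta_i$ contains a cycle and has girth at least $10^4\rho_i$;
\item each reduced path of length $\rho_i$ in $\Theta_i$ is the only path in $\bigsqcup_j\Theta_j$ with its label.
\end{itemize}
\end{defn}

Let $G$ be the group generated by $a,b$ whose relations are the labels of the closed paths. Let $(X,d)$ be its Cayley graph, whose vertex set we identify with $G$. The sequence satisfies the graphical $C'(10^{-4})$ condition of \cite{Gru,GS}. So $G$ is torsion-free, and finitely many of the $\Theta_i$ define a hyperbolic group \cite{Gru}. Every label-preserving map $\Theta_i\to X$ is an isometric embedding with convex image \cite[Lemma 2.15]{GS}. In particular $G$ is infinite, and it is either cyclic or acylindrically hyperbolic \cite[Theorem 1.2]{GS}.

We call such an image $R$ a \emph{relator}, and put $\rho_R=\rho_i$. The identification of $R$ with $\Theta_i$ is unique, and a vertex lies in $|\Theta_i|$ copies of $\Theta_i$. A reduced path contained in two distinct relators $R,R'$ is shorter than $\min(\rho_R,\rho_{R'})$.

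Every simple closed path in $X$ bounds a \emph{reduced disc diagram} $\Delta$ \cite[Lemma 2.4]{GS}. What we use is that the boundary of each face $\Pi$ maps injectively into a relator $R_\Pi$, and that its interior arcs are shorter than $\rho_{R_\Pi}$. Here an arc is a maximal path whose inner vertices have degree $2$. Suppose that $\Delta$ has at least two faces. If $\Pi$ has $\mathrm{ext}(\Pi)$ exterior and $\mathrm{int}(\Pi)$ interior arcs, put $\kappa(\Pi)=2\,\mathrm{ext}(\Pi)+\mathrm{int}(\Pi)-6$. Then
\begin{equation}\label{eq:euler}
\kappa(\Pi)\geq3\,\mathrm{ext}(\Pi)-6,\qquad\sum_\Pi\kappa(\Pi)\leq-6.
\end{equation}
The first inequality holds because exterior arcs of $\Pi$ are never consecutive, and the second follows from Euler's formula \cite[Lemma 2.14]{GS}. In particular two faces have one exterior arc and at most three interior arcs (Greendlinger's lemma). So Dehn's algorithm applies: a word of length $r$ which is trivial in $G$ is already trivial in the group defined by the $\Theta_i$ of girth less than $2r$.

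\begin{lem}\label{lem:diagram}
Let the boundary of a reduced disc diagram consist of at most three paths mapped to geodesics, and of a possibly trivial path $\tau$ mapped into a relator $R$. Assume that $R_\Pi\neq R$ whenever $\Pi$ has an edge on $\tau$. Then $|\tau|\leq4\rho_R$, and every face with an exterior edge has at most $10$ interior arcs.
\end{lem}
\begin{proof}
A subpath of $\tau$ lying on a face $\Pi$ is shorter than $\min(\rho_R,\rho_{R_\Pi})$, so we may assume that there are at least two faces. Let $j(\Pi)$ be the number of arcs of $\Pi$ contained in $\tau$. At most four faces have a corner of the polygon in the interior of an exterior arc, and these satisfy $\kappa\geq3j-3$. Any other face with at least two arcs on geodesic sides satisfies $\kappa\geq3j$. The remaining faces have more than $5000$ arcs, since a geodesic arc covers at most half of a face boundary. By \eqref{eq:euler} they do not occur. It follows that $\kappa\leq6$ for every face, which gives the second assertion, and that $\sum j(\Pi)\leq2$. So $\tau$ is a union of at most four paths, each lying on one face.
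\end{proof}

\subsection{Projections onto relators}
We write $[x,y]$ for a geodesic from $x$ to $y$, and $I(x,y)$ for the union of all of them. Let $P_R(x)$ be the set of vertices of $R$ closest to $x$, and put
\[D_R(x,y)=\rho_R^{-1}\operatorname{diam}\big(P_R(x)\cup P_R(y)\big).\]
Each $D_R$ satisfies the triangle inequality. Estimates of the following kind are familiar (compare \cite{ACGH}). We prove them in the form that we need.

\begin{prop}\label{prop:proj}
Let $R\neq R'$ be relators.
\begin{enumerate}
\item[(P1)] If $[x,y]$ misses $R$, then $D_R(x,y)\leq4$. Otherwise $[x,y]\cap R$ is a segment, whose length differs from $\rho_RD_R(x,y)$ by at most $8\rho_R$.
\item[(P2)] $D_R(x,y)\leq9$ for $x,y\in R'$.
\item[(P3)] If $p\in R$, $p'\in R'$ and $D_{R'}(x,p)>17$, then $D_R(x,p')\leq17$ and $d(x,R')<d(x,R)$.
\item[(P4)] In a geodesic triangle with vertices $x,y,z$, an edge or a vertex lying on exactly one side belongs to a relator $R''$ for which any two of $D_{R''}(x,y)$, $D_{R''}(y,z)$, $D_{R''}(z,x)$ have sum at least $4000$.
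\end{enumerate}
\end{prop}
\begin{proof}
We claim that $d(p,q)\leq4\rho_R$ if $p,q\in R$ are joined by a concatenation $\omega$ of at most three geodesics which meets $R$ only in $p$ and $q$. We may assume that $d(p,q)\geq2$ and, after shortening the three geodesics, that $\omega$ is simple. Take a reduced disc diagram for the simple closed path $\omega[q,p]$. Among the simple paths $\tau$ from $q$ to $p$ in the diagram which map into $R$, choose one for which the disc bounded by $\omega\tau$ has the fewest faces. Suppose that a face $\Pi$ of this disc with $R_\Pi=R$ has an edge on $\tau$. Then $\tau\cup\partial\Pi$ contains another such path, which avoids this edge and bounds a smaller disc, a contradiction. So Lemma \ref{lem:diagram} applies and proves the claim.

The claim gives $\operatorname{diam}P_R(x)\leq4\rho_R$. Let $p\in P_R(x)$ and $q\in P_R(y)$. If $[x,y]$ misses $R$, apply the claim to $[p,x][x,y][y,q]$. Otherwise $[x,y]\cap R$ is a segment $[p',q']$ by convexity, and we apply it to $[p,x][x,p']$ and $[q,y][y,q']$. This proves (P1), and (P2) follows since $R'$ is convex.

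For (P3), let $u$ be a point of $R\cup R'$ closest to $x$. By (P1), $D_R(x,u)\leq8$ and $D_{R'}(x,u)\leq8$. If $u\in R$, (P2) would give $D_{R'}(x,p)\leq17$. So every such $u$ lies in $R'\setminus R$, and both conclusions follow.

For (P4) it suffices to treat an edge. Follow its side in both directions until the other two sides are met, and close up within those two sides. This gives a simple closed path through the edge, made of at most three subpaths of the sides. In a reduced disc diagram for it, let $\Pi$ be the face containing the edge, and $R''=R_\Pi$. By Lemma \ref{lem:diagram}, at least $(10^4-10)\rho_{R''}$ edges of $R''$ lie on the triangle. By (P1) the three numbers have sum at least $10^4-34$, and each is at most the sum of the other two.
\end{proof}

\section{A pointwise characterization of Kazhdan projections}\label{sec:pointwise}

\subsection{Proof of Theorem \ref{thm:pointwise}}
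Theorem \ref{thm:dlS} gives (2)$\implies$(1), and (1)$\implies$(3) is trivial. Assume (3), and let $\cF$ be stable under $\ell_p$-sums.

Fix $f\in C_c(G)$ with $\int f=1$, and put $Q=S\operatorname{supp}f$. For every affine action $\sigma$ with linear part in $\cF$,
\[\sigma(g)\sigma(f)x-\sigma(f)x=\int\big(f(g^{-1}h)-f(h)\big)(\sigma(h)x-x)\,dh.\]
By \eqref{eq:CQ} and H\"older's inequality, there are a function $\omega\colon G\to[0,\infty)$ tending to $0$ at $1$ and a constant $K$, both independent of $\sigma$ and $x$, such that
\begin{align}
\|\sigma(g)\sigma(f)x-\sigma(f)x\|&\leq\omega(g)\,\delta_S^\sigma(x),\label{eq:reg1}\\
\delta_S^\sigma(\sigma(f)x)^p&\leq K\int_Q\|\sigma(h)x-x\|^p\,dh.\label{eq:reg2}
\end{align}
Let $\cP$ be the class of affine actions with linear part in $\cF$ such that $\|\sigma(g)0\|\leq\omega(g)$ for all $g$. Let $\mathcal M$ be the set of finitely supported complex measures of mass $1$, and put
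\[\Phi(\mu,\sigma)=\int_Q\|\sigma(h)\sigma(\mu)0-\sigma(\mu)0\|^p\,dh\qquad(\mu\in\mathcal M,\ \sigma\in\cP).\]
Put $\eta=2^{-p}/K$. By \eqref{eq:CQ} there is $\varepsilon>0$ such that $\delta_S^\sigma(\sigma(\mu)0)<\varepsilon$ implies $\Phi(\mu,\sigma)\leq\eta$.

We first show that there is a finite set $F\subset\mathcal M$ with $\min_{\mu\in F}\delta_S^\sigma(\sigma(\mu)0)<\varepsilon$ for all $\sigma\in\cP$. Otherwise, choose a counterexample for each $F$ and take their ultraproduct along a cofinal ultrafilter. By Proposition \ref{prop:ultra} we get $\sigma\in\cP$ with $\delta_S^\sigma(\sigma(\mu)0)\geq\varepsilon$ for all $\mu\in\mathcal M$. The points $\sigma(\mu)0$ form the linear span of $\sigma(G)0$. Its closure is invariant under $\sigma$ and under the linear part of $\sigma$. As $\cF$ is stable under subrepresentations, the restriction of $\sigma$ to this closure contradicts (3).

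Next, the vectors $(\Phi(\mu,\sigma))_{\mu\in F}$, for $\sigma\in\cP$, form a convex subset of $\mathbf R^F$. Indeed, if $\sigma,\sigma'\in\cP$ have cocycles $b,b'$ and $0\leq t\leq1$, the cocycle $t^{1/p}b\oplus(1-t)^{1/p}b'$ in the $\ell_p$-sum defines $\sigma''\in\cP$ with
\[\Phi(\cdot,\sigma'')=t\Phi(\cdot,\sigma)+(1-t)\Phi(\cdot,\sigma').\]
This convex set misses $(\eta,\infty)^F$. A separating hyperplane gives a probability vector $(\lambda_\mu)_{\mu\in F}$ with $\sum\lambda_\mu\Phi(\mu,\sigma)\leq\eta$ for all $\sigma\in\cP$. Since $\Phi$ is convex in its first variable, $\nu=\sum\lambda_\mu\mu$ satisfies $\Phi(\nu,\sigma)\leq\eta$ for all $\sigma\in\cP$.

Put $m=f*\nu*f$. To check \eqref{eq:halving} we may rescale and assume that $\delta_S^\sigma(x)=1$. By \eqref{eq:reg1}, moving the origin to $\sigma(f)x$ turns $\sigma$ into an element of $\cP$. Then \eqref{eq:reg2}, applied to the point $\sigma(\nu*f)x$, gives $\delta_S^\sigma(\sigma(m)x)^p\leq K\eta=2^{-p}$.\qed

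\begin{rem}\label{rem:sums}
Let $G=\Z$, and let $\cF$ consist of the zero representation and the characters $n\mapsto z^n$ with $|z-1|=\frac12$. This class is stable under subrepresentations and ultraproducts, and $H^1$ vanishes on it. A Kazhdan projection would give a Laurent polynomial $P$ with $P(1)=1$ and $|P|<1$ on this circle, against the maximum principle. So stability under sums cannot be dropped.
\end{rem}

\subsection{Strong property (T) as a fixed point property}

\begin{cor}\label{cor:DG}
Let $\cE$ be a saturated class of Banach spaces and $s>0$. The following are equivalent.
\begin{enumerate}
\item $\cC_{\cF(\cE,s\ell+C)}(G)$ has a Kazhdan projection for every $C>0$.
\item Every affine action on a space in $\cE$ whose linear part satisfies $\|\pi(g)\|=O(e^{s\ell(g)})$ has a fixed point.
\end{enumerate}
\end{cor}
\begin{proof}
The classes $\cF(\cE,s\ell+C)$ are saturated, so (2)$\implies$(1) follows from Theorem \ref{thm:pointwise}. The converse is Lafforgue's \cite[\S5.3]{Laf09}, and goes as follows. Summing a geometric series shows that the cocycle satisfies $\|b(g)\|=O(e^{s\ell(g)})$. So the representation $(x,t)\mapsto(\pi(g)x+tb(g),t)$ on $E\oplus_p\C$ lies in some $\cF(\cE,s\ell+C)$. The Kazhdan projection maps $(0,1)$ to an invariant vector $(x,1)$, and $x$ is a fixed point.
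\end{proof}

\section{Relators which reduce displacement}\label{sec:relators}

We construct labelled graphs $\Theta(n,L)$ whose relations imply \eqref{eq:halving}. The gain is exponential in $n$, and the group elements involved have length $O(nL)$. Throughout this section $k=5\cdot10^4$.

\subsection{A graph of large girth}
Let $n\geq1$, $N=8^n$, $J=\F_8^n$ and $J^*=J\setminus\{0\}$. Identify the set $\F_8$ with $\{1,2,3,4\}\times\{+,-\}$, and call $u\cdot j\in\F_8$ the \emph{colour} of $(u,j)\in J^*\times J$. For fixed $u$, all colours are equally frequent.

\begin{lem}\label{lem:gamma}
There is an integer $q_0\geq2$ such that for every $n$ there are a finite set $Q$ and an oriented graph $\Gamma_n$ with vertex set $Q\times J$, in which each edge has a \emph{type} in $\{1,2,3,4\}$ and each half-edge has a \emph{name}, with the following properties.
\begin{enumerate}
\item $\Gamma_n$ has girth at least $k$, diameter less than $k$, and at most $2^{q_0n-1}$ half-edges.
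\item The half-edges at a vertex have distinct names. An edge is determined by the ordered pair of names of its initial and terminal half-edges.
\item For each $(c,u,j)\in Q\times J^*\times J$ there is a half-edge $h_{c,u,j}$ at $(c,j)$ with name $(c,u)$. For each $\tau$, those of colour $(\tau,+)$ and those of colour $(\tau,-)$ are respectively the initial and the terminal half-edges of one and the same set of edges of type $\tau$.
\end{enumerate}
\end{lem}
\begin{proof}
We start from Margulis's Cayley graphs \cite{Mar}. Let $A=\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and let $B$ be its transpose. The matrices $A^lBA^{-l}$ with $1\leq l\leq N(N-1)/2$ freely generate a free group, and they and their inverses have norm at most $3N^4$. So no nonempty reduced word of length less than $k$ in them is trivial in $Q=\mathrm{SL}_2(\Z/N^{5k}\Z)$. Index their images as $x_{u,j}$, by the pairs whose colour has sign $+$.

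For each $\tau$, choose a bijection $(u,j)\mapsto(u',j')$ from the pairs of colour $(\tau,+)$ to the pairs of colour $(\tau,-)$. For each $c\in Q$, draw an edge of type $\tau$ from $(c,j)$ to $(cx_{u,j},j')$, and name its half-edges $(c,u)$ and $(cx_{u,j},u')$. The projection onto the Cayley graph of $Q$ is bijective on edges. So the girth is at least $k$, and (2) and (3) hold.

As long as two vertices are at distance at least $k$, possibly infinite, join them by an edge of type $1$ whose half-edges get new names. This preserves the properties already obtained. The final graph is simple and has at most $N^{20k+1}$ vertices, so we can take $q_0=120k+7$.
\end{proof}

\subsection{The labelling}
Let $L\geq1$ be an integer, and put
\[q=q_0n,\quad\Lambda=qL,\quad\alpha=a^L,\quad\beta=b^L,\quad(t_1,t_2,t_3,t_4)=(b,\,ba,\,\beta,\,\beta\alpha).\]
Assign injectively to each name a word in $\beta\{\alpha,\beta\}^{q-1}$, and let $\phi(h)$ be the word assigned to the name of a half-edge $h$. It is a positive word of length $\Lambda$ in $a,b$.

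For a vertex $v$ of $\Gamma_n$, let $T_v$ be the tree whose vertices are the suffixes of the words $\phi(h)$, for $h$ at $v$, with an edge labelled $s$ from $sw$ to $w$ for $s\in\{a,b\}$. We identify the empty suffix with $v$. For each edge of $\Gamma_n$ of type $\tau$, with initial half-edge $h$ at $v$ and terminal half-edge $h'$ at $v'$, join the leaf $\phi(h)$ of $T_v$ to the leaf $\phi(h')$ of $T_{v'}$ by a new path labelled
\begin{equation}\label{eq:core}
\phi(h)^{-1}\alpha^{-1}\,t_\tau\,\alpha\,\phi(h').
\end{equation}
We call these paths \emph{cores}, and denote the resulting graph by $\Theta(n,L)$. Each core contains one \emph{source}, with two outgoing edges labelled $a$ and $b$. Every other vertex has at most one outgoing edge. A vertex with two incoming edges lies in a tree $T_v$, and these edges have different labels. So $\Theta(n,L)$ is a labelled graph in our sense.

\begin{lem}\label{lem:theta}
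Put $\rho=10\Lambda=10q_0nL$.
\begin{enumerate}
\item $\Theta(n,L)$ is connected, contains a cycle, has girth at least $10^4\rho$, and has at most $\rho2^q$ vertices.
\item A reduced path of length $\rho$ in $\Theta(n,L)$ is determined by its label.
\item If $n'L'\geq10nL$, no reduced word of length $\rho$ can be read both in $\Theta(n,L)$ and in $\Theta(n',L')$.
\end{enumerate}
\end{lem}
\begin{proof}
Cores have length between $2\Lambda$ and $4\Lambda$, and the trees have diameter at most $2\Lambda$. Cycles exist because the vertices of $\Gamma_n$ have degree at least $7$, and each cycle contains at least $k$ cores. With Lemma \ref{lem:gamma} (1), this gives (1).

A reduced path of length $10\Lambda$ contains a whole core. So for (2) it suffices to show that the word \eqref{eq:core} is read only once. Any path reading it is at a source when it passes from $\alpha^{-1}$ to $t_\tau$. Say that this source comes from an edge of type $\tau_1$ with half-edges $h_1,h_1'$. The two directed paths leaving it read $\alpha\phi(h_1)\phi(h_1)$ and $t_{\tau_1}\alpha\phi(h_1')\phi(h_1')$. The first gives $\phi(h)=\phi(h_1)$. Since all the words $\phi(\cdot)$ begin with $b$, both $t_\tau\alpha$ and $t_{\tau_1}\alpha$ are the longest prefix of the second of the form $b^la^{l'}$. Hence $\phi(h')=\phi(h_1')$, and we conclude by Lemma \ref{lem:gamma} (2).

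Directed paths in $\Theta(n,L)$ are shorter than $4\Lambda$, so along a path of length $10\Lambda$ the sign of the letters changes at least twice. On a reduced path in $\Theta(n',L')$, one of two consecutive sign changes occurs at a source and the other in a tree. They are therefore more than $q_0n'L'\geq10\Lambda$ apart. This proves (3).
\end{proof}

\subsection{The displacement inequality}
Let $G$ be a group generated by $a,b$ in which the labels of the closed paths of $\Theta(n,L)$ are trivial. Put $S_L=\{1,a,b,\alpha,\beta\}^{\pm1}$ and $r_n=6kq_0n$.

\begin{prop}\label{prop:contraction}
There is a finitely supported probability measure $m$ on $G$ with the following property. Let $\cE$ and $\theta$ be as in Lemma \ref{lem:walsh}. Let $\sigma$ be an affine action on $E\in\cE$ with linear part $\pi$, and put $M=\max\{\|\pi(g)\|:g\in S_L^{r_n}\}$. Then
\[\delta^\sigma_{S_L}(\sigma(m)x)\leq112\,r_nM^4e^{-3\theta n}\,\delta^\sigma_{S_L}(x)\qquad(x\in E).\]
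\end{prop}
\begin{proof}
Put $w_h=\alpha\phi(h)\phi(h)$, and write $w_{c,u}$ for $w_h$ when $h$ has name $(c,u)$. An edge of $\Gamma_n$ of type $\tau$ from $v$ to $v'$ gives a path from $v$ to $v'$ labelled $w_h^{-1}t_\tau w_{h'}\in S_L^{6q}$. Let $g_v\in G$ be the label of a path to $v$ from a fixed vertex of $\Gamma_n$. Then $g_v\in S_L^{r_n}$ and
\begin{equation}\label{eq:link}
w_hg_v^{-1}=t_\tau\,w_{h'}g_{v'}^{-1}.
\end{equation}
Let $(c,u,j)$ be uniform in $Q\times J^*\times J$. Let $m$ be the law of $w_{c,u}g_{(c,j)}^{-1}$, and let $m_\zeta$ be its law conditioned on $u\cdot j=\zeta$. By \eqref{eq:link} and Lemma \ref{lem:gamma} (3),
\begin{equation}\label{eq:mpm}
\sigma(m_{(\tau,+)})x=\sigma(t_\tau)\sigma(m_{(\tau,-)})x.
\end{equation}

We now compare $m_\zeta$ with $m$. Put $y_{c,j}=\sigma(g_{(c,j)}^{-1})x-x$, so that $\|y_{c,j}\|\leq r_nM\delta^\sigma_{S_L}(x)$ and
\[\sigma(w_{c,u}g_{(c,j)}^{-1})x=\sigma(w_{c,u})x+\pi(w_{c,u})y_{c,j}.\]
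Expand the indicator of $\zeta$ in the characters $\chi\colon\F_8\to\{\pm1\}$. Since $\E_j\chi(u\cdot j)=0$ for $\chi\neq1$, we get
\[\sigma(m_\zeta)x-\sigma(m)x=\sum_{\chi\neq1}\chi(\zeta)\,\E_{c,u}\,\pi(w_{c,u})\,\E_j\,\chi(u\cdot j)\,y_{c,j}.\]
For $\chi\neq1$, the map $u\mapsto\chi(u\cdot{})$ is a bijection from $J\cong\F_2^{3n}$ to its dual group. So Lemma \ref{lem:walsh} applies, with an extra factor $N/(N-1)\leq2$ because $u$ ranges over $J^*$. As there are seven nontrivial characters, the point $z=\sigma(m)x$ satisfies
\[\|\sigma(m_\zeta)x-z\|\leq\eta:=28\,r_nM^2e^{-3\theta n}\,\delta^\sigma_{S_L}(x)\]
for every colour $\zeta$. By \eqref{eq:mpm}, $\|\sigma(t_\tau)z-z\|\leq(M+1)\eta\leq2M\eta$. Finally every $s\in S_L$ is of the form $t^{-1}t'$ with $t,t'\in\{1,t_1,\dots,t_4\}$. Hence $\|\sigma(s)z-z\|\leq M\|\sigma(t')z-\sigma(t)z\|\leq4M^2\eta$.
\end{proof}

\section{Representations of subexponential growth}\label{sec:subexp}

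In this section $(\Theta_i,\rho_i)$ is an arbitrary admissible sequence, and $G$ and $X$ are as in \S\ref{sub:sc}.

\begin{thm}\label{thm:subexp}
If $\log|\Theta_i|=o(\rho_i)$, then $G$ has an affine action without fixed point on a Hilbert space, whose linear part satisfies $\|\pi(g)\|\leq e^{o(\ell(g))}$.
\end{thm}

For $v\in\C[G]$ and $F\subset G$, write $v(F)=\sum_{x\in F}v(x)$. We attach to each vertex $o$ a Hilbert norm $\|v\|_o$, which is a weighted $\ell_2$-norm of masses $v(F)$, and we compare these norms. Some of the sets $F$ are shadows seen from $o$. Moving $o$ can send a geodesic to the other side of a large relator, and so change many shadows. To pay for this we also record, with a large weight, where geodesics leave each relator.

\subsection{Exits}
Order the vertices of each $\Theta_i$, and transport these orders to the relators. For a vertex $x$, we define the \emph{exit} $e_R(x)\in R$ by induction on $d(x,R)$. Call a relator $R'$ a \emph{successor of $R$ towards $x$} if it meets $R$, if $d(x,R')<d(x,R)$, and if
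\begin{equation}\label{eq:succ}
d(e_{R'}(x),R\cap R')\geq1000\rho_{R'}.
\end{equation}
Let $e_R(x)$ be the smallest vertex of $R$ which lies in a successor, or the smallest vertex of $P_R(x)$ if there is no successor. This definition is $G$-equivariant.

\begin{lem}\label{lem:exit}
Let $p=e_R(x)$.
\begin{enumerate}
\item $D_R(x,p)\leq17$.
\item Let $R'\neq R$ and $q\in R\cap R'$. Then $R'$ is a successor of $R$ towards $x$ if and only if \eqref{eq:succ} holds. This implies $D_{R'}(q,x)\geq983$, and is implied by $D_{R'}(q,x)\geq1020$.
\item If there is no successor, $p$ is the last vertex in $R$ of every geodesic from a vertex of $R$ to $x$.
\item Suppose that $D_R(o,p)\geq200$, that $y\in R$, and that $D_{R''}(o,x)\leq400$ for all relators $R''\ni y$. Then $y\in I(o,x)$ if and only if $y\in I(o,p)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) This is clear if $p\in P_R(x)$. If $p$ lies in a successor $R'$, then $D_{R'}(x,p)\geq983$ by induction, and (P3) applies.

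(2) The two numerical implications follow from (1) and from $\operatorname{diam}(R\cap R')<\rho_{R'}$. By (P3), $D_{R'}(q,x)\geq983$ forces $d(x,R')<d(x,R)$.

(3) We may assume that $x\notin R$. Suppose that a geodesic $[p',x]$ meets $R$ only in $p'\neq p$. The first edge of $[p,x]$ is not in $R$, so it lies neither on $[p,p']$ nor on $[p',x]$. By (P4) and (P2) it lies in a relator $R'\neq R$ with $D_{R'}(p,x)\geq3991$. By (2) this is a successor, a contradiction.

(4) If there is no successor, (P1) and (3) show that every geodesic $[o,x]$ meets $R$ and leaves it at $p$, and the assertion follows. Suppose that $p$ lies in a successor $R'$. By (P3), $D_{R'}(o,p)\leq17$. So $D_{R'}(o,x)\geq966$, and $y\notin R'$. A geodesic $[p,x]$ meets $R$ and $R'$ in initial segments. The second is too long to lie in $R\cap R'$, so it contains the first. Hence $y\notin[p,x]$.

If $y$ were in exactly one of $I(o,x)$ and $I(o,p)$, (P4) would give a relator $R''\ni y$ with $D_{R''}(o,p)\geq3600$ and $D_{R''}(x,p)\geq3600$. By (1), $R''\neq R$. Then (P3) gives $D_R(o,y)\leq17$ and $D_R(x,y)\leq17$, whereas $D_R(o,x)\geq183$.
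\end{proof}

From now on we use Lemma \ref{lem:exit} (1) without comment. The advantage of exits over closest points is the exact equality in Lemma \ref{lem:screen}.

\begin{defn}
A set $c$ \emph{screens} two vertices $x,x'$ from a vertex $z$ in each of the following cases.
\begin{enumerate}
\item[(a)] $c$ is a relator, $e_c(x)$ and $e_c(x')$ are the same vertex $y$, and $D_c(z,y)\geq100$.
\item[(b)] $c=\{y\}$, where $y\neq z$ lies in $I(z,x)\cap I(z,x')$, and $D_R(z,x)\leq300$ and $D_R(z,x')\leq300$ for every relator $R\ni y$.
\end{enumerate}
\end{defn}

\begin{lem}\label{lem:screen}
If $c$ screens $x,x'$ from $z$, then $z\notin I(x,x')$, and $e_R(x)=e_R(x')$ for every relator $R\ni z$ with $c\not\subset R$.
\end{lem}
\begin{proof}
Let $\cB$ be the set of relators $R$ with $c\not\subset R$ such that $z\in R$ or $D_R(z,y)\geq100$. We prove the equality for all $R\in\cB$. The letter $\xi$ stands for either $x$ or $x'$.

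\emph{Step 1. Let $q$ be $z$ or a vertex of some $R\in\cB$. Then $q\notin I(x,x')$, and $D_{R'}(y,\xi)\leq17$ for every relator $R'\ni q$ with $c\not\subset R'$.}

By (P2) or (P3), $D_{R''}(z,q)\leq17$ for every relator $R''\supset c$. In case (a) this gives $D_c(q,\xi)\geq66$, and the second assertion follows from (P3). By (P1), a geodesic $[q,x]$ has length at least $58\rho_c$ in $c$. A geodesic $[x,x']$ has length at most $42\rho_c$ in $c$, because $D_c(x,x')\leq34$. So $q\notin I(x,x')$.

In case (b) we get
\begin{equation}\label{eq:317}
D_{R''}(q,\xi)\leq317\quad\text{for all }R''\ni y.
\end{equation}
Also $y\notin I(z,q)$. This is clear if $q=z$. Otherwise every geodesic $[z,y]$ meets $R$, while $y\notin R$ and $q\in R$, and we use the convexity of $R$. Now (P4), applied to the triangle $z,q,\xi$, shows that $y$ lies on every geodesic $[q,\xi]$. As a geodesic cannot visit $y$ twice, $q\notin I(x,x')$. By convexity the part of $[q,\xi]$ from $y$ to $\xi$ misses $R'$, so $D_{R'}(y,\xi)\leq4$.

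\emph{Step 2. Let $R'\neq c$ be a successor of $R\in\cB$ towards $\xi$. Then $R'\in\cB$ and $d(y,R')<d(y,R)$.}

Take $q\in R\cap R'$, so that $D_{R'}(q,\xi)\geq983$. We have $c\not\subset R'$; in case (b) this follows from \eqref{eq:317}. By Step 1, $D_{R'}(q,y)\geq966$. By (P3), $d(y,R')<d(y,R)$ and $D_R(y,q)\leq17$. Moreover $D_{R'}(z,q)\leq17$. Indeed this follows from (P2) if $z\in R$, and otherwise from (P3) and $D_R(z,q)\geq83$. So $D_{R'}(z,y)\geq949$, and $R'\in\cB$.

\emph{Step 3. Conclusion.} We argue by induction on $d(y,R)$, for $R\in\cB$. By Step 2, $e_{R'}(x)=e_{R'}(x')$ for every successor $R'$ of $R$ towards $x$ or $x'$. By Lemma \ref{lem:exit} (2), $R$ therefore has the same successors towards $x$ and towards $x'$. If it has one, we are done.

Otherwise let $p=e_R(x)\in P_R(x)$. By Step 1, $R$ misses $I(x,x')$. So $x\notin R$, and the first edge of $[p,x]$ lies neither in $R$ nor on $[x,x']$. If it were not on $[p,x']$, (P4) would give a relator $R'\neq R$ through $p$ with $D_{R'}(p,\xi)\geq2000$ for some $\xi$, that is, a successor. So $[p,x']$ leaves $R$ at $p$, and $e_R(x')=p$ by Lemma \ref{lem:exit} (3).
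\end{proof}

\subsection{A nested family of sets}
For $p\in R$, for vertices $o,y$ and for $t>0$, define \emph{sectors} and \emph{shadows} by
\begin{align*}
A(R,p)&=\{x:e_R(x)=p\},\\
\Sh^t_o(y)&=\{x:y\in I(o,x)\text{ and }D_R(o,e_R(x))<t\text{ for all }R\ni y\}.
\end{align*}
Fix $o$. The \emph{nodes at $y$} are the singleton $\{y\}$, the shadow $\Sh_o^{200}(y)$, and the sectors $A(R,p)$ with $y\in R$ and $D_R(o,p)\geq200$. The \emph{cell} of such a sector is $R$, and the cell of the shadow is $\{y\}$.

If $y\in I(o,x)$, then $x$ lies in a node at $y$. If $x$ lies in the shadow node at $y$, then every geodesic $[o,x]$ contains $y$, by (P4) applied to a bigon. If $x$ lies in a sector node with cell $R$, then every $[o,x]$ has length at least $175\rho_R$ in $R$, by (P1). In particular each vertex lies in finitely many nodes.

Write $z\sim_yo$ if some geodesic $[o,z]$ avoids $y$ and $D_R(o,z)\leq20$ for all $R\ni y$.

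\begin{lem}\label{lem:node}
Let $x,x'$ lie in the same node at $y$.
\begin{enumerate}
\item If $z\sim_yo$, then $z\notin I(x,x')$, and $e_R(x)=e_R(x')$ for every relator $R$ which contains $z$ but not $y$.
\item If $D_R(o,x)\geq100$ and a geodesic $[o,x]$ visits $y$ after leaving $R$, then $e_R(x)=e_R(x')$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) This is trivial for a singleton. Otherwise the cell of the node screens $x,x'$ from $z$, and Lemma \ref{lem:screen} applies. Indeed, for a sector $A(c,p)$ we have $D_c(z,p)\geq180$. For a shadow we have $D_R(z,x)\leq237$ for all $R\ni y$, and $y\in I(z,x)$ by (P4); the same holds for $x'$.

(2) Take $z\in[o,x]\cap R$. By (P1), $D_R(o,y)\geq96$. By (P3), $D_{R''}(o,z)\leq17$ for all $R''\ni y$. So $z\sim_yo$ and (1) applies.
\end{proof}

\begin{lem}\label{lem:nested}
Of two nodes which intersect, one contains the other.
\end{lem}
\begin{proof}
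Let $B,B'$ be shadow or sector nodes containing $x$. Fix a geodesic $\gamma=[o,x]$, and let $y,y'$ be its last vertices in the two cells. Suppose that $y=y'$. Then the cells cannot be a vertex and a relator, by the definition of shadows. They cannot be distinct relators, as these would share a long segment of $\gamma$. So $B=B'$.

We may now assume that $y$ precedes $y'$, and we show that every $x'\in B'$ lies in $B$. If $B$ is a sector, this is Lemma \ref{lem:node} (2). So let $B=\Sh_o^{200}(y)$.

Suppose that $B'$ is a sector with cell $c$. As $x\in B\cap B'$, we have $y\notin c$. So $\gamma$ misses $c$ up to $y$, and $D_c(o,y)\leq4$. Thus $c$ screens $x,x'$ from $y$. By Lemma \ref{lem:screen}, $e_R(x')=e_R(x)$ for all $R\ni y$, and $y\notin I(x,x')$. Then (P4) gives $y\in I(o,x')$, so $x'\in B$.

Suppose that $B'=\Sh_o^{200}(y')$. Some geodesic $[o,x']$ visits $y$ and then $y'$. If a relator $R\ni y$ had $D_R(o,e_R(x'))\geq200$, it would not contain $y'$. Lemma \ref{lem:node} (2), with $x$ and $x'$ exchanged, would give $e_R(x)=e_R(x')$, contradicting $x\in B$. So $x'\in B$.
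\end{proof}

Say that $F\subset G$ is \emph{determined} by a family $\cL$ of nodes if $F\subset\bigcup\cL$, and if two vertices lying in exactly the same members of $\cL$ are both in $F$ or both outside $F$. In that case
\begin{equation}\label{eq:determined}
|v(F)|\leq\sum_{B\in\cL}|v(B)|\qquad(v\in\C[G]).
\end{equation}
To see this, discard empty members and repetitions. Let $\varepsilon_B$ be the value of $1_F$ on the vertices whose smallest member of $\cL$ is $B$, or $0$ if there is no such vertex. Let $B^\uparrow$ be the smallest member strictly containing $B$, and put $\varepsilon_{B^\uparrow}=0$ if there is none. By Lemma \ref{lem:nested}, $1_F=\sum_B(\varepsilon_B-\varepsilon_{B^\uparrow})1_B$.

Fix $v\in\C[G]$, and put
\[\nu(y)=\sum_{\substack{R\ni y,\ p\in R\\D_R(o,p)\geq200}}|v(A(R,p))|,\qquad\mu(y)=|v(y)|+|v(\Sh_o^{200}(y))|+\nu(y).\]

\begin{lem}\label{lem:shadow}
If $z=o$ or $z\sim_yo$, then $|v(\Sh_z^{300}(y))-v(\Sh_o^{200}(y))|\leq\nu(y)$.
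\end{lem}
\begin{proof}
Consider the condition $(*)$ on $x$ that $D_R(z,e_R(x))<300$ for all $R\ni y$. It depends only on the sector nodes at $y$ which contain $x$, and it holds if there are none. Under $(*)$ we have $D_R(o,x)\leq337$ for all $R\ni y$, and by (P4) $y\in I(z,x)$ is equivalent to $y\in I(o,x)$.

So the two shadows agree outside the sector nodes at $y$. Let $x$ lie in such a node $A(R,p)$. Then $x\notin\Sh_o^{200}(y)$. By Lemma \ref{lem:exit} (4), $x\in\Sh_z^{300}(y)$ if and only if $(*)$ holds and $y\in I(o,p)$. Thus $\Sh_z^{300}(y)$ is the disjoint union of $\Sh_o^{200}(y)$ and of a set determined by the sector nodes at $y$. We conclude by \eqref{eq:determined}.
\end{proof}

\subsection{The norms}
For $p\in R$, put $\Omega(R,p)=\{z:D_R(z,p)\geq200\}$. This set is infinite. Indeed, by the girth bound there is $q\in R$ with $d(p,q)\geq209\rho_R$, and by (P2) every other relator through $q$ is contained in $\Omega(R,p)$. With $u=d(o,\Omega(R,p))/\rho_R$, define
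\[w_o(R,p)=|R|^{2-2u}\ \text{ if }u\leq2,\qquad w_o(R,p)=0\ \text{ if }u>2.\]
The sector nodes have weight $|R|^2$. By (P1), $w_o(R,p)>0$ implies $D_R(o,p)\geq190$. Put
\[\|v\|_o^2=\sum_y|v(y)|^2+\sum_y|v(\Sh_o^{300}(y))|^2+\sum_R\sum_{p\in R}w_o(R,p)^2\,|v(A(R,p))|^2.\]
Each vertex contributes to finitely many terms, by (P1). So this is a Hilbert norm on $\C[G]$. For left translations we have $\|gv\|_{go}=\|v\|_o$.

Since $\sum_{R\ni y}\sum_{p\in R}|R|^{-3}=\sum_i|\Theta_i|^{-1}\leq1$, the Cauchy--Schwarz inequality bounds $\nu(y)^2$ by the sum of $|R|^3|v(A(R,p))|^2$ over the sector nodes at $y$. Summing over $y$ gives $\sum_y\nu(y)^2\leq\|v\|_o^2$; only the third sum in the norm is used here. By Lemma \ref{lem:shadow}, $\mu(y)\leq|v(y)|+|v(\Sh_o^{300}(y))|+2\nu(y)$. Hence
\begin{equation}\label{eq:Z}
Z:=\sum_y\mu(y)^2\leq6\|v\|_o^2.
\end{equation}

\begin{prop}\label{prop:compare}
If $\log|\Theta_i|=o(\rho_i)$, there is a function $K$ with $\log K(r)=o(r)$ such that $\|v\|_{o'}\leq K(d(o,o'))\|v\|_o$ for all $o,o'$ and $v$.
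\end{prop}
\begin{proof}
Nodes always refer to $o$. Let $r=d(o,o')$ and fix a geodesic $\gamma=[o,o']$. Let $\cN$ be the set of relators $R$ which meet $\gamma$ and satisfy $\rho_R\leq r$. Put
\[H_0=\gamma\cup\bigcup_{R\in\cN}R,\qquad H_1=\bigcup_{z\in H_0}[o,z],\]
with one geodesic chosen for each $z$. As $H_0$ is connected, $|H_1|\leq|H_0|^2$. By the hypothesis, the number
\[\sum_{R\in\cN}|R|^5\leq(r+1)\sum_{\rho_i\leq r}|\Theta_i|^6\]
is bounded by a subexponential function of $r$, and so are $|H_0|$ and $|H_1|$. If $R\notin\cN$, then $D_R(o,z)\leq9$ for $z\in\gamma$ by (P1). So by (P2),
\begin{equation}\label{eq:far}
D_R(o,z)\leq18\qquad(R\notin\cN,\ z\in H_0).
\end{equation}
Write $Y^+$ for the $1$-neighbourhood of a set $Y$, so that $|Y^+|\leq5|Y|$. The first sum in $\|v\|_{o'}^2$ does not depend on the base point. We split the other terms into three groups.

\emph{Shadows at $y\notin H_0$.} By \eqref{eq:far}, $o'\sim_yo$. Lemma \ref{lem:shadow} gives $|v(\Sh_{o'}^{300}(y))|\leq\mu(y)$. These terms contribute at most $Z$.

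\emph{Sectors with $R\notin\cN$.} Since $o\mapsto d(o,\Omega(R,p))$ is $1$-Lipschitz,
\[w_{o'}(R,p)\leq K_0(r)\max\big(w_o(R,p),|R|^{-2}\big),\qquad K_0(r)=\sup_i|\Theta_i|^{2\min(r/\rho_i,\,2)}.\]
By the hypothesis, $K_0$ is finite and subexponential. Suppose that $w_{o'}(R,p)>0$. By \eqref{eq:far}, every $x\in A(R,p)$ satisfies $D_R(o,x)\geq155$. Either $x\in R$, or $x$ lies in a node at the vertex which follows $R$ on $[o,x]$. By Lemma \ref{lem:node} (2), this node is contained in $A(R,p)$. So $A(R,p)$ is a union of nodes at vertices of $R^+$, and \eqref{eq:determined} gives
\[|v(A(R,p))|^2\leq5|R|\sum_{y\in R^+}\mu(y)^2.\]
A vertex lies in $R^+$ for at most $5|\Theta_i|$ copies $R$ of $\Theta_i$. So the sum of $|R|^{-4}|v(A(R,p))|^2$ over these pairs $(R,p)$ is at most $25Z\sum_i|\Theta_i|^{-1}\leq25Z$. This group of terms contributes at most $K_0(r)^2(\|v\|_o^2+25Z)$.

\emph{The remaining terms.} Let $F$ be $A(R,p)$ with $R\in\cN$, or $\Sh_{o'}^{300}(z)$ with $z\in H_0$. We claim that $F$ is determined by the nodes at vertices of $H_1^+$. These nodes cover $G$, since those at $o$ already do. Let $x\neq x'$ lie in exactly the same such nodes. Then $x\notin H_1$, because singletons are nodes. Let $y$ be the first vertex of a geodesic $[o,x]$ outside $H_1$. Both $x$ and $x'$ lie in one node at $y$. By \eqref{eq:far}, every $z\in H_0$ satisfies $z\sim_yo$. So by Lemma \ref{lem:node} (1), $I(x,x')$ misses $H_0$, and $e_R(x)=e_R(x')$ for all $R\in\cN$. This proves the claim for sectors.

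Suppose that $x\in\Sh_{o'}^{300}(z)$, and let $R\ni z$. Then $D_R(o',e_R(x'))<300$. This is clear if $R\in\cN$. If it failed for some $R\notin\cN$, then by \eqref{eq:far} the sector $A(R,e_R(x'))$ would be a node at $z$. It would contain $x$, which is impossible. Since $z\notin I(x,x')$, (P4) applied to $o',x,x'$ now gives $z\in I(o',x')$. So $x'\in\Sh_{o'}^{300}(z)$, and the claim is proved.

By \eqref{eq:determined}, $|v(F)|^2\leq5|H_1|Z$. The remaining terms therefore contribute at most
\[5|H_1|\Big(|H_0|+\sum_{R\in\cN}|R|^5\Big)Z.\]
We conclude by \eqref{eq:Z}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:subexp}]
Take for $o$ the identity of $G$, and let $\mathcal H$ be the completion of $\C[G]$ for $\|\cdot\|_o$. By Proposition \ref{prop:compare}, left translation extends to a representation $\pi$ on $\mathcal H$ with $\|\pi(g)\|\leq K(\ell(g))$. The nodes at $o$ cover $G$, so $|v(G)|\leq\mu(o)$ by \eqref{eq:determined}. Hence the invariant linear form $v\mapsto v(G)$ extends to $\mathcal H$. So does each form $v\mapsto v(A(R,p))$, since it is bounded by $\|v\|_z$ for $z\in\Omega(R,p)$.

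Let $v\in\mathcal H$ be invariant, and let $p\in R$. The infinitely many pairs $(g^{-1}R,g^{-1}p)$ with $g\in\Omega(R,p)$ have weight $w_o\geq1$, and $v$ gives the same mass $v(A(R,p))$ to their sectors. So this mass is $0$. For fixed $R$ the sectors $A(R,p)$ form a finite partition of $G$, so $v(G)=0$. Thus $G$ has no fixed point in the invariant affine hyperplane $\{v\in\mathcal H:v(G)=1\}$.
\end{proof}

\section{Applications}

\subsection{Proof of Theorem \ref{thm:family}}
Given $\bL$, put
\[n_1=1,\qquad n_{i+1}=10n_iL_i,\qquad\Theta_i=\Theta(n_i,L_i),\qquad\rho_i=10q_0n_iL_i\geq10^i.\]
By Lemma \ref{lem:theta} this sequence is admissible. Let $G_\bL$ be the associated group. The first $i$ graphs depend only on $L_1,\dots,L_i$. By Dehn's algorithm, they determine the relations of length at most $10^i$. So $\bL\mapsto G_\bL$ is continuous.

Let $\cE$ have nontrivial type, let $\theta$ be given by Lemma \ref{lem:walsh}, and let $s\geq0$ and $C>0$. Apply Proposition \ref{prop:contraction} to $\Theta_i$. For linear parts in $\cF(\cE,s\ell+C)$ we have $M\leq\exp(C+6kq_0sL_in_i)$. We obtain a probability measure which multiplies $\delta^\sigma_{S_{L_i}}$ by at most
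\[672\,kq_0n_i\,\exp\big(4C+(24kq_0sL_i-3\theta)n_i\big),\]
for every affine action $\sigma$ with linear part in this class. Suppose that this number is at most $\frac12$ for some $i$. Then Theorem \ref{thm:dlS}, for the generating set $S_{L_i}$, gives a Kazhdan projection in $\cC_{\cF(\cE,s\ell+C)}(G_\bL)$ and a fixed point for each of these actions.

For $s=0$ the number tends to $0$, which proves (1). If $L_i\leq L$ for infinitely many $i$, take $s=\theta/(12kq_0L)$. For every $C$, the number tends to $0$ along these $i$. This proves (2).

By Lemma \ref{lem:theta} (1),
\[\frac{\log|\Theta_i|}{\rho_i}\leq\frac{\log\rho_i}{\rho_i}+\frac{\log2}{10L_i}.\]
So (3) follows from Theorem \ref{thm:subexp} and Corollary \ref{cor:DG}. Finally, $G_\bL$ is not infinite cyclic by (1), and the remaining assertions were recalled in \S\ref{sub:sc}.\qed

\subsection{Strong property (T) in the space of marked groups}
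Let $\cE$ be a saturated class of nontrivial type. It contains the Hilbert spaces, so by Theorem \ref{thm:family},
\begin{equation}\label{eq:dichotomy}
G_\bL\text{ has strong property (T) with respect to }\cE\iff\liminf L_i<\infty.
\end{equation}

\begin{cor}\label{cor:notopen}
The group $G_{(1,2,3,\dots)}$ has $(\overline{\mathrm F}_\cE)$ but not strong property (T) with respect to $\cE$. The group $G=G_{(1,1,1,\dots)}$ has strong Banach property (T), but it is a limit of marked groups without strong property (T) with respect to $\cE$. No finitely presented group which surjects onto $G$ has strong property (T) with respect to $\cE$.
\end{cor}
\begin{proof}
The first assertion is contained in Theorem \ref{thm:family}. Let $\bL_r=(1,\dots,1,r+1,r+2,\dots)$, with $r$ initial terms equal to $1$. Then $G_{\bL_r}\to G$, which gives the second assertion. Let $G_r$ be the group defined by the first $r$ graphs of $G$. It surjects onto $G_{\bL_r}$, and $G$ is the direct limit of the $G_r$. A surjection from a finitely presented group onto $G$ lifts to a surjection onto $G_r$ for large $r$. As strong property (T) passes to quotients, the last assertion follows from \eqref{eq:dichotomy}.
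\end{proof}

\begin{cor}\label{cor:borel}
In the space of marked groups on two generators, the set of groups with strong property (T) with respect to $\cE$ is $G_{\delta\sigma}$ and is not $F_{\sigma\delta}$.
\end{cor}
\begin{proof}
Let $U_{s,C}$ be the set of marked groups for which every affine action with linear part in $\cF(\cE,s\ell+C)$ has a fixed point. By Corollary \ref{cor:DG}, our set is $\bigcup_{j\geq1}\bigcap_{C\geq1}U_{1/j,C}$, with $j$ and $C$ integers.

We check that $U_{s,C}$ is open, by the argument of \cite[Theorem 5.12]{dlS}. Let $G_j\to G$ with $G\in U_{s,C}$ and $G_j\notin U_{s,C}$. Theorem \ref{thm:pointwise} gives a measure $m$ on $G$, which we lift to the free group. By Theorem \ref{thm:dlS}, $m*m$ violates \eqref{eq:halving} for some affine action $\sigma_j$ of $G_j$ with linear part in $\cF(\cE,s\ell+C)$. After translating and rescaling, $\delta_S^{\sigma_j}(0)=1$ and $\delta_S^{\sigma_j}(\sigma_j(m*m)0)>\frac12$. An ultraproduct $\sigma$ of the $\sigma_j$ is an action of $G$ with linear part in $\cF(\cE,s\ell+C)$. It satisfies $\delta_S^\sigma(0)=1$ and $\delta_S^\sigma(\sigma(m*m)0)\geq\frac12$, whereas the choice of $m$ gives the upper bound $\frac14$. So $U_{s,C}$ is open, and our set is $G_{\delta\sigma}$.

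By \eqref{eq:dichotomy}, its preimage under the continuous map $\bL\mapsto G_\bL$ is the complement of $\{\bL:L_i\to\infty\}$. The latter set is $\boldsymbol\Pi^0_3$-complete \cite[\S23.A]{Kec}, so its complement is not $F_{\sigma\delta}$.
\end{proof}

\subsection{Hyperbolic spaces and embeddings}

\begin{cor}\label{cor:embedding}
There is a finitely generated group with strong Banach property (T) and a non-elementary acylindrical action on a Gromov hyperbolic space. Every countable group embeds in a $2$-generated group with strong Banach property (T).
\end{cor}
\begin{proof}
The group $G_{(1,1,\dots)}$ is acylindrically hyperbolic and has strong Banach property (T). Acylindrically hyperbolic groups are SQ-universal \cite{DGO}, so every countable group embeds in one of its quotients.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACGH} G.~Arzhantseva, C.~Cashen, D.~Gruber and D.~Hume.
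Negative curvature in graphical small cancellation groups. arXiv:1602.03767.

\bibitem{BBFS} M.~Bestvina, K.~Bromberg, K.~Fujiwara and A.~Sisto.
Acylindrical actions on projection complexes. {\em Enseign. Math.}, 65:1--32, 2019.

\bibitem{Bou} J.~Bourgain.
A Hausdorff--Young inequality for $B$-convex Banach spaces. {\em Pacific J. Math.}, 101:255--262, 1982.

\bibitem{DGO} F.~Dahmani, V.~Guirardel and D.~Osin.
Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces. {\em Mem. Amer. Math. Soc.}, 245(1156), 2017.

\bibitem{DM} C.~Dru\c{t}u and J.~M.~Mackay.
Actions of acylindrically hyperbolic groups on $\ell^1$. arXiv:2309.12915.

\bibitem{DN} C.~Dru\c{t}u and P.~W.~Nowak.
Kazhdan projections, random walks and ergodic theorems. {\em J. Reine Angew. Math.}, 754:49--86, 2019.

\bibitem{Gro} M.~Gromov.
Random walk in random groups. {\em Geom. Funct. Anal.}, 13:73--146, 2003.

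\bibitem{Gru} D.~Gruber.
Groups with graphical $C(6)$ and $C(7)$ small cancellation presentations. {\em Trans. Amer. Math. Soc.}, 367:2051--2078, 2015.

\bibitem{GS} D.~Gruber and A.~Sisto.
Infinitely presented graphical small cancellation groups are acylindrically hyperbolic. {\em Ann. Inst. Fourier}, 68:2501--2552, 2018. arXiv:1408.4488.

\bibitem{Kec} A.~S.~Kechris.
{\em Classical descriptive set theory}. Graduate Texts in Mathematics 156, Springer, 1995.

\bibitem{dLdlS15} T.~de Laat and M.~de la Salle.
Strong property (T) for higher-rank simple Lie groups. {\em Proc. Lond. Math. Soc. (3)}, 111:936--966, 2015.

\bibitem{dLdlS21} T.~de Laat and M.~de la Salle.
Banach space actions and $L^2$-spectral gap. {\em Anal. PDE}, 14:45--76, 2021.

\bibitem{Laf08} V.~Lafforgue.
Un renforcement de la propri\'et\'e (T). {\em Duke Math. J.}, 143:559--602, 2008.

\bibitem{Laf09} V.~Lafforgue.
Propri\'et\'e (T) renforc\'ee banachique et transformation de Fourier rapide. {\em J. Topol. Anal.}, 1:191--206, 2009.

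\bibitem{Laj} H.~Lajoinie-Dodel.
Strong property (T) and relatively hyperbolic groups. arXiv:2312.14296.

\bibitem{LdlSW} J.~L\'ecureux, M.~de la Salle and S.~Witzel.
Strong property (T), weak amenability and $\ell^p$-cohomology in $\widetilde A_2$-buildings. arXiv:2010.07043.

\bibitem{Liao} B.~Liao.
Strong Banach property (T) for simple algebraic groups of higher rank. {\em J. Topol. Anal.}, 6:75--105, 2014.

\bibitem{Mar} G.~A.~Margulis.
Explicit constructions of graphs without short cycles and low density codes. {\em Combinatorica}, 2:71--78, 1982.

\bibitem{MO} A.~Minasyan and D.~Osin.
Acylindrically hyperbolic groups with exotic properties. {\em J. Algebra}, 522:218--235, 2019.

\bibitem{NS} A.~Naor and L.~Silberman.
Poincar\'e inequalities, embeddings, and wild groups. {\em Compos. Math.}, 147:1546--1572, 2011.

\bibitem{Nay} S.~Nayatani.
Fixed-point property for affine actions on a Hilbert space. arXiv:1705.02644.

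\bibitem{Pis} G.~Pisier.
Sur les espaces de Banach qui ne contiennent pas uniform\'ement de $\ell^1_n$. {\em C. R. Acad. Sci. Paris S\'er. A}, 277:991--994, 1973.

\bibitem{dlS} M.~de la Salle.
A local characterization of Kazhdan projections and applications. {\em Comment. Math. Helv.}, 94:623--660, 2019. arXiv:1604.01616.

\bibitem{dlS19} M.~de la Salle.
Strong property (T) for higher-rank lattices. {\em Acta Math.}, 223:151--193, 2019.

\bibitem{Sha} Y.~Shalom.
Rigidity of commensurators and irreducible lattices. {\em Invent. Math.}, 141:1--54, 2000.

\bibitem{Yao} J.~Yao.
Strong Banach property (T) for $\mathrm{SL}_3(\mathbb R)$. arXiv:2611.30842.

\end{thebibliography}
\end{document}
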